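\documentclass[reqno,12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem*{Remarks}{Remarks}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Gm}{\mathbb{G}_{\rm m}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\dR}{{\rm dR}}
\newcommand{\B}{{\rm B}}
\newcommand{\li}{{\rm lim}}
\newcommand{\MT}{{\rm MT}}
\newcommand{\dd}{\textup{d}}

\begin{document}

\title{On the algebraic values of diagonals of rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

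\begin{abstract}
Let $f$ be the diagonal of a rational function with algebraic coefficients, and assume that $f$ is not an algebraic function. We show that $f(\alpha)$ is transcendental for all but finitely many algebraic numbers $\alpha$ in the disk of convergence. For diagonals in three variables, the only arithmetic input is W\"ustholz's theorem. For any number of variables, the input is the period theorem announced by OpenAI in December 2026, and the values are then not even periods. The main step depends on neither input. It is a finiteness theorem for a real analytic equation, which handles at once all the fibres carrying extra Hodge classes, although these fibres may be dense. We also deduce from the period theorem that P\'olya's return probabilities are transcendental in every dimension $d\geq 3$.
\end{abstract}

\section{Introduction}

The subject of this paper is the transcendence problem for the $G$-functions of Siegel~\cite{siegel}. For his other class, the $E$-functions, the Siegel--Shidlovskii theorem gives a satisfactory answer: a transcendental $E$-function takes algebraic values at only finitely many algebraic points (see~\cite{beukers}). We prove the same statement for the $G$-functions most often met in combinatorics and statistical mechanics, namely the diagonals.

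We view $\Qbar$ as a subfield of $\C$. The word {\em period} has the meaning of Kontsevich and Zagier~\cite{KZ}, without inverting $\pi$; every algebraic number is a period.

\begin{defi}
Let $R=P/Q$ with $P,Q\in\Qbar[x_0,\ldots,x_n]$, $n\geq1$ and $Q(0)\neq0$. If the Taylor expansion of $R$ is $\sum a_{k_0,\ldots,k_n}x_0^{k_0}\cdots x_n^{k_n}$, the diagonal of $R$ is the series
$$f(z)=\sum_{k=0}^\infty a_{k,\ldots,k}\,z^k .$$
We call $f$ a diagonal in $n+1$ variables.
\end{defi}

Diagonals in two variables are algebraic, so that three is the first interesting number of variables. The generating series of multiple binomial sums are diagonals~\cite{BLS}. Christol~\cite{christol} conjectures that every $G$-function with integer coefficients is one.

Earlier results on the values of these functions are of three kinds. The method of Siegel and Bombieri~\cite{bombieri,andre} applies to all $G$-functions, but it only excludes algebraic values of bounded degree, and only at points very close to~$0$. The theorems of Schneider~\cite{schneider} and W\"ustholz~\cite{wustholz} give transcendence, and they have been applied to particular families of abelian integrals, above all to Gauss' hypergeometric function~\cite{wolfart,EY}. Finally, the period theorem announced by OpenAI~\cite{openai} (Theorem~\ref{theo:period} below) reduces the study of one value to that of the Mumford--Tate group of one fibre of a family. This settles the question at the Hodge generic algebraic points (see~\cite{BBU} for their density). But the other algebraic points can be dense too, as complex multiplication shows, and their Mumford--Tate groups are in general unknown. Our first result covers all algebraic points.

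\begin{theo}\label{theo:1}
Let $f$ be a diagonal, transcendental over $\Qbar(z)$. Let $\Omega\subset\C$ be a connected semialgebraic open set carrying a holomorphic branch of $f$, still denoted by $f$; for instance, $\Omega$ may be the disk of convergence.
\begin{enumerate}
\item[$(i)$] If $f$ is a diagonal in three variables, then $f(\alpha)$ is transcendental for all but finitely many $\alpha\in\Omega\cap\Qbar$.
\item[$(ii)$] In any number of variables, Theorem~\ref{theo:period} implies that for all but finitely many $\alpha\in\Omega\cap\Qbar$, the number $f(\alpha)$ is not a period. In particular it is transcendental.
\end{enumerate}
\end{theo}

In \S\ref{ssec:constr} we attach to $R$ a finite set $\Sigma\subset\Qbar$, over which the underlying family degenerates. The exceptions can often be located in terms of this set.

\begin{theo}\label{theo:2}
Assume in addition that the minimal homogeneous linear differential equation of $f$ has no non-zero algebraic solution. Then in both parts of Theorem~\ref{theo:1}, every exceptional point belongs to $\Sigma$ or is a zero of $f$.
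\end{theo}

For the Green function of the simple random walk on $\Z^d$,
$$
G_d(z)=\frac1{(2\pi)^d}\int_{[0,2\pi]^d}\frac{\dd\theta_1\cdots\dd\theta_d}{1-\frac zd(\cos\theta_1+\cdots+\cos\theta_d)},
$$
a direct argument leaves no exception and reaches the singular point $z=1$.

\begin{theo}\label{theo:3}
Let $d\geq3$. Theorem~\ref{theo:period} implies that $G_d(\alpha)$ is not a period, for any $\alpha\in\Qbar$ with $0<|\alpha|\leq1$. In particular P\'olya's return probability $1-1/G_d(1)$ is transcendental.
\end{theo}

\begin{Remarks}
a) Theorem~\ref{theo:period} is very recent and has not been refereed. We use it as a black box and have not checked its proof. We take its scope from the accounts in~\cite[\S4.2]{xiang} and~\cite[\S1.1]{ising}, which spell out only the cases they need. The statements that mention it may therefore be read as conditional on it. Theorem~\ref{theo:1}$(i)$, the corresponding case of Theorem~\ref{theo:2}, and all of \S\S\ref{sec:variation}--\ref{sec:finite} are independent of it.

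b) Exceptional points do occur: for any $A\in\Qbar[z]$, the diagonal $1+A(z)f(z)$ takes the value $1$ at the roots of $A$.

c) Theorem~\ref{theo:1} is false for general $G$-functions, even those coming from geometry. Beukers and Wolfart~\cite{BW} showed that ${}_2F_1(\frac1{12},\frac5{12};\frac12;z)$ takes algebraic values on a dense set of algebraic points. So the proof must use a property of diagonals beyond their being period functions; this is Lemma~\ref{lem:limit}.

d) For $d=3$, the transcendence of $G_d(1)$ follows from Watson's formula~\cite{watson} and Schneider's theorem. For $d\geq4$ we know no earlier proof of its irrationality.

e) We replace countably many algebraic conditions on $\alpha$ with a single real analytic one. A device of this kind was used by Corvaja, Masser and Zannier~\cite{CMZ} and by Jones and Schmidt~\cite{JS}, who replace the torsion points of a vector extension with its maximal compact subgroup. The description of diagonals as integrals over vanishing cycles is due to Deligne~\cite{deligne} and Christol (see~\cite{christol}); its link with limit weights goes back to~\cite[Chapter~IX]{andre}.
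\end{Remarks}

In \S\ref{sec:technical} we recall some Hodge theory and state the two arithmetic inputs. In \S\ref{sec:variation} we attach a variation of mixed Hodge structure to a diagonal, and prove that a transcendental diagonal remains transcendental over the fields generated by period maps. In \S\ref{sec:finite} we combine this with the Ax--Schanuel theorem to obtain our main tool, Theorem~\ref{theo:finite}. Theorems~\ref{theo:1} and~\ref{theo:2} are proved in \S\ref{sec:proofs}, and Theorem~\ref{theo:3} in \S\ref{sec:green}. Some questions are raised in \S\ref{sec:persp}.

\section{Technical lemmas}\label{sec:technical}

\subsection{Mixed Hodge structures and their variations}\label{ssec:hodge}

General references are~\cite{PS} and~\cite{SZ}. A rational mixed Hodge structure $(V,W,F)$ has Deligne's decomposition $V_\C=\bigoplus I^{p,q}$, where
\begin{equation}\label{eq:Ipq}
I^{p,q}=F^p\cap W_{p+q}\cap\Big(\overline{F^q}\cap W_{p+q}+\sum_{j\geq1}\overline{F^{q-j}}\cap W_{p+q-j-1}\Big).
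\end{equation}
One has $F^a=\bigoplus_{p\geq a}I^{p,q}$ and $W_k=\bigoplus_{p+q\leq k}I^{p,q}$. The decomposition is compatible with morphisms, duals and tensor products.

By a {\em variation} we mean an admissible, graded-polarizable variation $\VV$ of rational mixed Hodge structure on a smooth connected complex algebraic curve $X$, whose monodromy preserves a lattice. The associated flat bundle is algebraic with regular singularities, and the Hodge bundles are algebraic. We write $V$ for the $\Q$-vector space of multivalued flat sections, and view the Hodge filtration as a multivalued holomorphic family $F(x)$ of filtrations of $V_\C$.

We call $\VV$ {\em neat} if its local monodromies are unipotent and the Zariski closure $H\subset{\rm GL}(V)$ of its monodromy group is connected. Every variation becomes neat on a finite \'etale cover of $X$. For a neat variation we shall use the following facts.
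\begin{itemize}
\item Let $t$ be a local coordinate at a puncture of $X$, let $N$ be the logarithm of the local monodromy, and put $\ell=\frac1{2i\pi}\log t$. Then $e^{-\ell N}F$ tends to a filtration $F_\li$ as $t\to0$. Together with the relative monodromy weight filtration $M$, it defines a mixed Hodge structure $V_\li$ on $V$. The functor $\VV\mapsto V_\li$ is exact and compatible with tensor operations.
\item The $H$-invariant vectors form a constant subvariation (theorem of the fixed part).
\item The radical of $H$ is unipotent, and $H$ is a normal subgroup of the Mumford--Tate group of a very general fibre~\cite{andreMT}.
\end{itemize}

The next lemma is well known.

\begin{lem}\label{lem:sub}
Let $\VV$ be a neat variation.
\begin{enumerate}
\item[$(i)$] Let $K\subset V$ be an $H$-stable subspace. If $K$ is a mixed Hodge substructure of one fibre, or of $V_\li$, then it defines a subvariation.
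\item[$(ii)$] The Lie algebra $\hh$ of $H$ defines a subvariation of ${\rm End}(\VV)$.
\end{enumerate}
\end{lem}

\begin{proof}
$(i)$ Let $r=\dim K$ and $L=\Lambda^rK$. The monodromy acts on this rational line through $\pm1$, hence trivially because $H$ is connected. So $L$ lies in the fixed part of $\Lambda^r\VV$. The fixed part is constant and $L$ is a substructure of it by assumption, so that $L$ is a subvariation. Now $K\otimes L$ is the kernel of the morphism $\VV\otimes L\to\Lambda^{r+1}\VV$.

$(ii)$ By normality, $\hh$ is stable under the Mumford--Tate group of a very general fibre. It is therefore a substructure at that point, and $(i)$ applies.
\end{proof}

\subsection{Linear relations between periods}

A {\em geometric structure} $V$ is a finite direct sum of groups $H^j(X,Y)(m)$, where $X$ is a variety over $\Qbar$, $Y$ is a closed subvariety and $m\in\Z$. It consists of a mixed Hodge structure $V_\B$, a $\Qbar$-vector space $V_\dR$ and the comparison isomorphism $\Pi:V_\dR\otimes\C\to V_\B\otimes\C$, through which we identify the two sides. The twist by $m$ multiplies $V_\B$ by $(2i\pi)^m$, leaves $V_\dR$ unchanged and lowers the weights by $2m$. The periods are the numbers $\gamma(\omega)$ with $\gamma\in V_\B^\vee$ and $\omega\in V_\dR$, where $V$ involves no twist~\cite{HM}. Such a $V$ has weights $\geq0$.

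\begin{defi}
We say that $V$ has property {\rm(P)} if, for any $\gamma\in V_\B^\vee$ and $\omega\in V_\dR$ with $\gamma(\omega)=0$, there is a mixed Hodge substructure $V_1\subset V_\B$ such that $\omega\in V_1\otimes\C$ and $\gamma(V_1)=0$.
\end{defi}

This property is invariant under twists. It passes to subobjects: extend $\gamma$ to the larger structure, then intersect $V_1$ with the smaller one. Our first input is the analytic subgroup theorem~\cite{wustholz}, in the form of~\cite[Theorem~9.7]{HW} applied to generalized Jacobians.

\begin{theo}[W\"ustholz]\label{theo:W}
If $C$ is a smooth curve over $\Qbar$, not necessarily connected or complete, then $H^1(C)$ has property {\rm(P)}.
\end{theo}

The second input is the genericity of the comparison isomorphism with respect to the Mumford--Tate group~\cite{openai}; see Remark a) above for its status.

\begin{theo}[Period theorem]\label{theo:period}
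Let $V$ be a geometric structure. Any closed $\Qbar$-subvariety of ${\rm Hom}(V_\dR,V_\B\otimes\Qbar)$ which contains the complex point $\Pi$ contains $g\Pi$ for every $g\in\MT(V_\B)(\C)$.
\end{theo}

\begin{lem}\label{lem:P}
\begin{enumerate}
\item[$(i)$] If $U$ is the complement of a non-empty curve $D\subset\PP^2$ defined over $\Qbar$, then $H^2(U)(2)\oplus\Q(0)$ has property {\rm(P)}.
\item[$(ii)$] Theorem~\ref{theo:period} implies that every geometric structure has property {\rm(P)}.
\end{enumerate}
\end{lem}

\begin{proof}
$(i)$ Let $D_{\rm sing}$ and $D^\circ$ be the singular and smooth loci of $D$. We have the Gysin sequence
$$H^2(\PP^2\setminus D_{\rm sing})\longrightarrow H^2(U)\longrightarrow H^1(D^\circ)(-1).$$
The first group is spanned by the class of $D$, which vanishes on $U$. Hence the residue map is injective. Since $H^1(\Gm)=\Q(-1)$, our structure embeds into $H^1(D^\circ\sqcup\Gm)(1)$, and Theorem~\ref{theo:W} applies.

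$(ii)$ If $\gamma(\omega)=0$ then $\gamma(g\omega)=0$ for all $g\in\MT(V_\B)(\C)$. The vectors $v$ such that $\gamma(gv)=0$ for all $g$ form a subspace which is defined over $\Q$ and stable under $\MT(V_\B)$. It is the required substructure.
\end{proof}

\begin{lem}\label{lem:weight}
Let $V$ and $V'$ be geometric structures with weights $\leq0$ and $\geq0$ respectively, such that $V\oplus V'$ has property {\rm(P)}. Let $\gamma\in V_\B^\vee$, $\omega\in V_\dR$, $\gamma'\in V_\B'^\vee$ and $\omega'\in V'_\dR$ satisfy $\gamma(\omega)=\gamma'(\omega')$. Then $\gamma(\omega)=\gamma(\omega^{(0)})$, where $\omega^{(0)}$ is the component of $\omega$ in $\bigoplus_{p+q=0}I^{p,q}$.
\end{lem}

\begin{proof}
There is a substructure $V_1$, killed by $(\gamma,-\gamma')$, such that $V_1\otimes\C$ contains $(\omega,\omega')$. Then $V_1\otimes\C$ also contains the component of this vector in $\bigoplus_{p+q<0}I^{p,q}$, which is $(\omega-\omega^{(0)},0)$.
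\end{proof}

\section{The variation attached to a diagonal}\label{sec:variation}

\subsection{Construction}\label{ssec:constr}

Let $f$ be the diagonal of $R=P/Q$. Put $\mathscr U=\{Q\neq0\}\subset\A^{n+1}$, and let $\varphi:\mathscr U\to\A^1$ be the map $x_0x_1\cdots x_n$. For $z\neq0$, the fibre $U_z=\varphi^{-1}(z)$ is an open subset of the torus with coordinates $x_1,\ldots,x_n$. Fix a small $\varepsilon>0$. For $0<|z|<\varepsilon^{n+1}$, Cauchy's formula gives
\begin{equation}\label{eq:cauchy}
f(z)=\frac1{(2i\pi)^n}\int_{T_z}R\,\frac{\dd x_1\wedge\cdots\wedge\dd x_n}{x_1\cdots x_n},
\qquad T_z=\{|x_1|=\cdots=|x_n|=\varepsilon\}\subset U_z .
\end{equation}
By resolution of singularities, there is a finite set $\Sigma\subset\Qbar$ containing $0$ such that, over $S=\A^1\setminus\Sigma$, the family $(U_z)$ is the complement of a relative normal crossing divisor in a smooth projective family. The geometric structures $H^n(U_z)(n)$ are then the fibres, at algebraic points, of a variation $\VV$ on $S$. Since $U_z$ is smooth of dimension $n$, the Hodge types $(p,q)$ of $\VV$ satisfy
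\begin{equation}\label{eq:types}
p\leq0\quad\mbox{and}\quad q\leq0 .
\end{equation}

The differential form in~\eqref{eq:cauchy} gives an algebraic section of the de Rham bundle, defined over $\Qbar$. We view it as a multivalued holomorphic function $\omega(z)\in V_\C$. Integration over $T_z$, divided by $(2i\pi)^n$, is a linear form $\gamma:V\to\Q$. To be precise, we fix a branch of the pair $(F(z),\omega(z))$ near $0$, called the {\em initial branch}, and use it to define $\gamma$. Then
$$f(z)=\gamma(\omega(z)),$$
and every branch of $f$ on $S$ is obtained in this way from a branch of $(F,\omega)$.

By~\eqref{eq:types}, the quotient $V/W_{-1}$ has type $(0,0)$. Its monodromy preserves a lattice and a definite form, so it is finite. The singularities being regular, the coordinates of $\omega(z)$ modulo $W_{-1}$ are {\em algebraic functions} of $z$.

\subsection{The limit at the origin}

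Let $V_\li$ be the limit of $\VV$ at $0$ along the initial branch, after a ramified base change that makes the local monodromy unipotent.

\begin{lem}\label{lem:limit}
The Hodge types of $V_\li$ satisfy~\eqref{eq:types}. Moreover $\gamma\circ N=0$ and $\gamma(M_{-1})=0$. In particular $\gamma:V_\li\to\Q(0)$ is a morphism of mixed Hodge structures.
\end{lem}

\begin{proof}
We have $F^1(z)=0$ for all $z$, hence $F^1_\li=0$; the symmetry of Hodge numbers gives the first assertion. The tori $T_z$ form a continuous family over a punctured disk, so that $\gamma\circ N=0$.

Up to the twist by $n$, $V_\li$ is the space of nearby cycles $\psi R^n\varphi_*\Q$. Consider the base change morphism $\psi R\varphi_*\Q\to R\Gamma(\varphi^{-1}(0),\psi\Q)$, followed by restriction to the origin of $\A^{n+1}$, which lies in $\mathscr U$. Both morphisms exist in the derived category of mixed Hodge modules~\cite{saito}. In degree $n$ we obtain a morphism of mixed Hodge structures
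$$r:V_\li\longrightarrow H^n(\Phi)(n),$$
where $\Phi$ is the Milnor fibre of $x_0\cdots x_n$ at the origin. The underlying map is the restriction from $U_z$ to its intersection with a small polydisk. This intersection retracts onto $T_z$, so that $\gamma$ factors through $r$. The target of $r$ does not depend on $Q$. For $Q=1$, the map $r$ is an isomorphism and its source is $H^n(\Gm^n)(n)=\Q(0)$. Hence the target is always pure of weight $0$, and $r(M_{-1})=0$.
\end{proof}

\subsection{Transcendence over period maps}

Let $F$ be a holomorphic family of filtrations of a fixed vector space. Given a field $E\supset\C$ of meromorphic functions, we denote by $E(F)$ the field obtained by adjoining the ratios of the Pl\"ucker coordinates of each step of $F$.

\begin{prop}\label{prop:trans}
Assume that $f$ is transcendental. Let $\rho:X\to S$ be a non-constant morphism from a smooth connected curve, and let $\VV'$ be a variation on $X$, possibly zero, with Hodge filtration $F'$. Near a point of $X$, choose any branch of $(F\circ\rho,\omega\circ\rho)$ and any branch of $F'$. Then $\gamma(\omega\circ\rho)$ is transcendental over $\C(X)(F\circ\rho,F')$.
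\end{prop}

\begin{proof}
We may remove finitely many points from $X$ and pass to a finite \'etale cover. So we assume that $\rho$ is a finite \'etale cover of a Zariski open subset of $S$, and that $\widetilde\VV=\rho^*\VV\oplus\VV'$ is neat, with group $H$ and Lie algebra $\hh$. The chosen branch is reached from the initial one along a path in $S$. We move this path into the open subset and lift it to $X$. Algebraic relations persist under analytic continuation, so we may work near a puncture of $X$ above $0$, with the initial branch. We extend $\gamma$ by zero on $V'$, write $\omega(x)$ for $\omega(\rho(x))$, and denote by $\widetilde F(x)$ the Hodge filtration of $\widetilde\VV$.

\medskip

\noindent a) Let $\mathfrak s=\{Y\in\hh_\C:\gamma\circ Y=0\}$, which is a Lie subalgebra. We claim that
\begin{equation}\label{eq:transv}
\hh_\C=\mathfrak s+\widetilde F^0(x)\hh_\C\quad\mbox{for all $x$ close enough to the puncture.}
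\end{equation}
By Lemma~\ref{lem:sub}, $\hh$ has a limit mixed Hodge structure, with Deligne decomposition $\bigoplus\hh^{a,b}$. Let $Y\in\hh^{a,b}$ with $a<0$. Then $Y$ preserves $V_\C$ and $V'_\C$. By Lemma~\ref{lem:limit}, it maps $V_\C$ into the sum of the spaces $I^{p,q}(V_\li)$ with $p<0$ and $q\leq0$. This sum is contained in $M_{-1}$, hence in $\ker\gamma$. Thus $Y\in\mathfrak s$, and $\hh_\C=\mathfrak s+\widetilde F^0_\li\hh_\C$.

The subspace ${\rm Ad}(e^{-\ell N})\widetilde F^0(x)\hh_\C$ tends to $\widetilde F^0_\li\hh_\C$. So its sum with $\mathfrak s$ is $\hh_\C$ when $x$ is close to the puncture. Since $N\in\mathfrak s$, the map ${\rm Ad}(e^{\ell N})$ preserves $\mathfrak s$, and~\eqref{eq:transv} follows.

\medskip

\noindent b) Suppose that the proposition fails. Then there is a relation
$$\sum_{j=0}^m c_j\big(x;\widetilde F(x)\big)\,\gamma(\omega(x))^j=0,\qquad c_m\big(x;\widetilde F(x)\big)\not\equiv0,$$
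where the $c_j$ are polynomials over $\C(X)$ in the Pl\"ucker vectors, multihomogeneous of the same multidegree. Fix a point $x$ at which~\eqref{eq:transv} holds, the coefficients of the $c_j$ are regular, and $c_m(x;\widetilde F(x))\neq0$. Continuation along the loops based at $x$ gives
\begin{equation}\label{eq:relh}
\sum_{j=0}^m c_j\big(x;h\widetilde F(x)\big)\,\gamma(h\omega(x))^j=0
\end{equation}
for all $h$ in the monodromy group. By Zariski density this holds for all $h\in H(\C)$.

Let $P_x$ be the identity component of the stabilizer of $\widetilde F(x)$ in $H(\C)$; its Lie algebra is $\widetilde F^0(x)\hh_\C$. An element $h\in P_x$ multiplies all the coefficients in~\eqref{eq:relh} by the same non-zero number. Therefore $\gamma(h\omega(x))$ takes finitely many values on $P_x$, and so it is constant on $P_x$. It follows that
$$\gamma\big(e^Yh\,\omega(x)\big)=\gamma(\omega(x))\quad\mbox{for all }Y\in\mathfrak s\mbox{ and }h\in P_x .$$
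By~\eqref{eq:transv}, the products $e^Yh$ fill a neighborhood of the identity in $H(\C)$. Since $H$ is connected, we get $\gamma(h\omega(x))=\gamma(\omega(x))$ for all $h\in H(\C)$. This is true for all $x$ in a non-empty open set, so that $f\circ\rho$ is single-valued on $X$. It has moderate growth at the punctures, hence it is rational on $X$. Thus $f$ is algebraic, a contradiction.
\end{proof}

\section{The part of weight zero}\label{sec:finite}

\subsection{Statement of the finiteness theorem}

We keep the notation of \S\ref{ssec:constr}. A {\em basic domain} is either an open disk whose closure lies in $S$, or an open sector of angle $<2\pi$ and small radius, with vertex in $\Sigma\cup\{\infty\}$. Finitely many basic domains cover $S$. Given a branch of $(F,\omega)$ on a basic domain, we put
$$c(z)=\gamma\big(\omega(z)^{0,0}\big),$$
where $\omega(z)^{0,0}$ is the component of $\omega(z)$ in the space $I^{0,0}$ of the fibre at $z$. By~\eqref{eq:types}, this is the whole component of weight zero. The function $c$ depends on both $F(z)$ and $\overline{F(z)}$, and in general it is not holomorphic.

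\begin{theo}\label{theo:finite}
Let $f$ be a transcendental diagonal, in any number of variables. For any basic domain $B$ and any branch of $(F,\omega)$ on $B$, the set
$$Z=\{z\in B:\ \gamma(\omega(z))=c(z)\}$$
is finite.
\end{theo}

The set $Z$ is defined by two real equations in two real variables. We have to show that they do not hold simultaneously along an arc.

\subsection{The Ax--Schanuel theorem}

\begin{theo}[Bl\'azquez-Sanz, Casale, Freitag, Nagloo]\label{theo:AS}
Consider an algebraic flat bundle with regular singularities on a smooth irreducible complex variety $X$. Assume that the Zariski closure $H$ of its monodromy group is connected and that the radical of $H$ is unipotent. Let $u$ be a non-constant holomorphic map from a disk to $X$ with Zariski dense image, and let $\mathscr Y$ be the matrix expressing an algebraic basis in a flat basis along $u$. Then the field generated by $u^*\C(X)$ and the entries of $\mathscr Y$ has transcendence degree at least $\dim H+1$ over $\C$.
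\end{theo}

This is~\cite[Theorem~A]{BCFN}, applied to the Zariski closure of the horizontal lift of $u$ in the principal $H$-bundle. That theorem requires $H$ to be {\em sparse}: no proper Lie subalgebra $\mathfrak k\subset\hh_\C$ has algebraic hull $\hh_\C$. This holds here. Indeed, by Chevalley's theorem such a $\mathfrak k$ would contain $[\hh_\C,\hh_\C]$; but $H/[H,H]$ is a vector group, so $\mathfrak k$ would already be algebraic.

\subsection{Proof of Theorem~\ref{theo:finite}}

\noindent a) {\em Reduction to an arc.} Near a point $\zeta\in\Sigma$, the entries of a fundamental matrix of $\VV$ are finite sums of terms $(z-\zeta)^a\log^k(z-\zeta)\,h(z)$, with $a\in\Q$ and $h$ holomorphic at $\zeta$. The same holds at infinity in the variable $1/z$. Hence $F$ and $\omega$ are definable on $B$ in the o-minimal structure $\R_{\rm an,exp}$. By~\eqref{eq:Ipq}, so are $c$ and $Z$. Assume that $Z$ is infinite. By analytic cell decomposition~\cite{DM}, it contains a non-constant real analytic arc $s\mapsto z(s)$.

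We extend $z(s)$ holomorphically to a small disk $\Delta$ centered at $0$, and denote by $\mathscr M$ the field of meromorphic functions on $\Delta$. It has the antilinear automorphism $h\mapsto h^*$, where $h^*(s)=\overline{h(\bar s)}$. We now view $z$, $F$ and a fundamental matrix $\mathscr Y$ of $\VV$ as functions of $s$, and we put $f_1=\gamma(\omega(z(s)))$. Consider the subfields
$$L_0=\C(z)(F),\qquad L=\C(z,\mathscr Y),\qquad E=L_0L_0^*=\C(z,z^*)(F,F^*)$$
of $\mathscr M$. We have $L_0(f_1)\subset L$, because $\omega$ and the Hodge bundles are algebraic.

Let $\VV^c$ be the variation attached to the complex conjugate of the rational function $R$; it lives on the conjugate curve $S^c$. Complex conjugation of points identifies its space of flat sections with $V$. Along the map $z^*:\Delta\to S^c$, its Hodge filtration is then $F^*$, and $\mathscr Y^*$ is a fundamental matrix.

\medskip

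\noindent b) {\em The functions $f_1$ and $f_1^*$ are algebraic over $E$.} The filtrations $F$ and $F^*$ of $V\otimes\mathscr M$ are defined over $E$. Hence so is the subspace
$$J=F^0\cap\Big(F^{*0}+\sum_{j\geq1}F^{*\,-j}\cap W_{-j-1}\Big).$$
Outside a discrete subset of $\Delta$, these sums and intersections commute with evaluation at $s$. If moreover $s$ is real, then $F^*(s)=\overline{F(s)}$, so that $J(s)=I^{0,0}$ by~\eqref{eq:Ipq}. Therefore $J$ projects isomorphically onto $(V/W_{-1})\otimes E$. Let $\sigma$ be the inverse map, which is $E$-linear.

Choose a basis $(e_j)$ of $V/W_{-1}$ and write $\omega(z)\equiv\sum g_j(z)e_j$. We saw in \S\ref{ssec:constr} that the $g_j$ are algebraic functions. As the arc lies in $Z$, the equality
$$f_1=\sum_j g_j(z)\,\gamma(\sigma e_j)$$
holds for all real $s$ outside a discrete set. It therefore holds in $\mathscr M$, and $f_1$ is algebraic over $E$. Since $E^*=E$, so is $f_1^*$.

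\medskip

\noindent c) {\em Assume that $z$ and $z^*$ are algebraically dependent.} Then $\C(z,z^*)$ is the function field of a smooth curve $X$. After shrinking $X$, the functions $z$ and $z^*$ are morphisms to $S$ and $S^c$. Apply Proposition~\ref{prop:trans} with $\rho=z$, taking for $\VV'$ the pull-back of $\VV^c$ by $z^*$. It shows that $f_1$ is transcendental over $E$, contradicting b).

\medskip

\noindent d) {\em Assume that $z$ and $z^*$ are algebraically independent.} Let $S_1\to S$ be a finite \'etale cover on which $\VV$ is neat, with group $G$ of dimension $g$. On $S_1\times S_1^c$, the direct sum of the pull-backs of $\VV$ and $\VV^c$ has algebraic monodromy group $G\times G$. A lift of $(z,z^*)$ has Zariski dense image in this surface, so Theorem~\ref{theo:AS} gives
\begin{equation}\label{eq:lower}
{\rm trdeg}_\C\,LL^*\geq2g+1 .
\end{equation}
On the other hand ${\rm trdeg}_\C L=g+1$, since the differential Galois group of a regular singular system is the Zariski closure of its monodromy group. Put $\tau={\rm trdeg}_\C L_0$. By Proposition~\ref{prop:trans} with $X=S$ and $\VV'=0$, the function $f_1$ is transcendental over $L_0$. So $L$ has transcendence degree $g-\tau$ over $L_0(f_1)$, and the same is true of $L^*$ over $L_0^*(f_1^*)$. By b), the field $E(f_1,f_1^*)$ has transcendence degree at most $2\tau$ over $\C$. Adding up, we find
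$${\rm trdeg}_\C\,LL^*\leq2\tau+2(g-\tau)=2g .$$
This contradicts~\eqref{eq:lower}, and Theorem~\ref{theo:finite} is proved.

\section{Proof of Theorems~\ref{theo:1} and~\ref{theo:2}}\label{sec:proofs}

\subsection{Finiteness of the exceptional set}

Cover $S$ with finitely many basic domains $B$. Each set $\Omega\cap B$ is semialgebraic, so it has finitely many connected components. On each component, $f=\gamma(\omega)$ for some branch of $(F,\omega)$ on $B$. By Theorem~\ref{theo:finite}, it is enough to check that every exceptional point $\alpha\in\Omega\cap S\cap\Qbar$ satisfies
\begin{equation}\label{eq:exc}
f(\alpha)=c(\alpha).
\end{equation}
The fibre of $\VV$ at $\alpha$ is the geometric structure $H^n(U_\alpha)(n)$, which has weights $\leq0$. The vector $\omega(\alpha)$ belongs to its de Rham space over $\Qbar$, and $\gamma$ is a rational linear form on it.

In case $(i)$ we have $n=2$, and $U_\alpha$ is the complement of a curve in $\PP^2$. An algebraic number has the form $\gamma'(\omega')$ for the structure $V'=\Q(0)$. So if $f(\alpha)$ is algebraic, Lemmas~\ref{lem:P}$(i)$ and~\ref{lem:weight} give~\eqref{eq:exc}.

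In case $(ii)$, assume that $f(\alpha)$ is a period. It has the form $\gamma'(\omega')$ for some geometric structure $V'$ with weights $\geq0$. Now~\eqref{eq:exc} follows from Lemmas~\ref{lem:P}$(ii)$ and~\ref{lem:weight}. This proves Theorem~\ref{theo:1}.

\subsection{Equations without algebraic solutions}

In view of~\eqref{eq:exc}, Theorem~\ref{theo:2} follows if $c$ vanishes identically on every branch. We pass to a finite \'etale cover on which $\VV$ is neat, with group $G$. Let $\mathscr A\subset{\rm End}(V)$ be the unital algebra generated by the Lie algebra of $G$. Since $G$ is connected, $\mathscr A$ is also the linear span of the monodromy group. Put
$$K=\{v\in V:\ \gamma(av)=0\mbox{ for all }a\in\mathscr A\}.$$
By Lemma~\ref{lem:sub}$(ii)$, $\mathscr A$ is a substructure of ${\rm End}(V_\li)$. By Lemma~\ref{lem:limit}, $K$ is then the kernel of a morphism $V_\li\to\mathscr A^\vee$. It is $G$-stable, so it is a subvariation by Lemma~\ref{lem:sub}$(i)$.

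Let $\lambda$ be a linear form on $V$ which vanishes on $K+W_{-1}$. As $\lambda(K)=0$, we have $\lambda=\gamma\circ a$ for some $a\in\mathscr A$. Hence $\lambda(\omega(z))$ is a linear combination of branches of $f$, and it solves the minimal equation of $f$. As $\lambda(W_{-1})=0$, this function is algebraic, so it is zero by assumption. We conclude that $\omega(z)\in(K+W_{-1})\otimes\C$ for all $z$. Since $K$ is a substructure of each fibre, this gives $\omega(z)^{0,0}\in K\otimes\C\subset\ker\gamma$. Thus $c=0$, which proves Theorem~\ref{theo:2}.

\section{Proof of Theorem~\ref{theo:3}}\label{sec:green}

Let $0<|\alpha|\leq1$. The integral defining $G_d(\alpha)$ converges absolutely because $d\geq3$. The real part of its integrand is at least $1/2$, so that $G_d(\alpha)\neq0$. Put
$$m=d-1,\qquad u_j=\tfrac12(x_j+x_j^{-1}),\qquad A=\frac d\alpha-u_1-\cdots-u_m .$$
On the torus $|x_1|=\cdots=|x_m|=1$ we have $A\notin[-1,1]$, except at one point when $\alpha=\pm1$; at that point $A=\pm1$. Integrating with respect to $\theta_d$, we obtain
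\begin{equation}\label{eq:green}
G_d(\alpha)=\frac d\alpha\cdot\frac1{(2i\pi)^m}\int_\Gamma\eta,\qquad
\eta=\frac{\dd x_1\wedge\cdots\wedge\dd x_m}{x_1\cdots x_m\,y}.
\end{equation}
Here $\eta$ is a regular form on the smooth $\Qbar$-variety $X=\{y^2=A^2-1\}\subset\Gm^{m+1}$. The chain $\Gamma$ is the graph of a continuous determination of $y$ over the torus, with the exceptional point removed if there is one. It is a closed oriented semialgebraic submanifold of $X$.

We claim that $\eta$ is square integrable on $X$. Let $\kappa(u)=|u^2-1|^{-1}$ for $u\in\C$. Since $|\dd x_j/x_j|^2=\kappa(u_j)\,|\dd u_j|^2$, the integral $\int_X|\eta\wedge\bar\eta|$ is a constant multiple of
$$\int_{\C^m}\kappa(u_1)\cdots\kappa(u_m)\,\kappa\Big(\frac d\alpha-u_1-\cdots-u_m\Big)\,|\dd u_1|^2\cdots|\dd u_m|^2 .$$
This is a value of the $d$-fold convolution of $\kappa$. By Young's inequality it is at most $\|\kappa\|_r^d$, where $r=d/(d-1)$. Now $\kappa\in L^r(\C)$ for $1<r<2$, and $d\geq3$, so the claim holds.

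Let $\overline X$ be a smooth projective compactification of $X$ over $\Qbar$ such that $Y=\overline X\setminus X$ is a normal crossing divisor. A square integrable holomorphic form of top degree extends across a divisor. So $\eta$ is regular on $\overline X$, and it defines a class in $H^m_\dR(\overline X,Y)$. The closure of $\Gamma$ defines a class in $H_m(\overline X,Y;\Q)$. Hence~\eqref{eq:green} reads $G_d(\alpha)=\gamma(\omega)$ for some $\gamma\in V_\B^\vee$ and $\omega\in V_\dR$, where $V=H^m(\overline X,Y)(m)$.

The group $H^m(\overline X,Y)=H^m_c(X)$ has weights $\leq m$, so that $V$ has weights $\leq-m<0$. If $G_d(\alpha)$ were a period, Lemmas~\ref{lem:P}$(ii)$ and~\ref{lem:weight} would give $G_d(\alpha)=0$, which is false. This proves Theorem~\ref{theo:3}.

\section{Perspectives}\label{sec:persp}

\subsection{Several functions}

Diagonals form a ring, so Theorem~\ref{theo:1}$(ii)$ applies to every non-constant polynomial in algebraically independent diagonals. The exceptional set depends on the polynomial, and this cannot be avoided as it can for $E$-functions.

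Indeed, let $f(z)={}_2F_1(\frac12,\frac12;1;z)$, and let $\tau(z)$ be the period ratio of the Legendre curve, with $f$ as denominator. On a small disk, write $\tau(-z)=a(z)\tau(z)+b(z)$ with $a$ and $b$ real. The two families have different singular fibres, so they are not isogenous, and the real analytic map $(a,b)$ has discrete fibres. Its image therefore contains an open set. Whenever $(a,b)$ is rational, the two curves are isogenous, and both $z$ and $f(-z)/f(z)$ are algebraic. Thus a transcendental quotient of diagonals can take algebraic values at infinitely many algebraic points. It would be interesting to characterize such quotients.

\subsection{Effectivity and singular points}

Outside the case of Theorem~\ref{theo:2}, our proof does not list the exceptional points, nor does it bound their number explicitly. It also says nothing about the points of $\Sigma$, which govern the asymptotic behavior of the Taylor coefficients of $f$. Theorem~\ref{theo:3} suggests that the constants in the local expansions at these points can be studied through the weights of the limit mixed Hodge structures.

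\def\refname{Bibliography}
\end{document}
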